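\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{re}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Derivation of the stationary Boltzmann equation from a force-free open gas of hard spheres on polynomial time scales}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} We consider hard spheres of diameter $\e$ in a convex region of $\R^3$. They are injected and absorbed at the boundary and move deterministically inside, without external force. For a large but fixed Knudsen number, and for reservoirs which need not be close to equilibrium, we prove that in the Boltzmann-Grad limit the empirical measure follows the nonlinear Boltzmann equation uniformly on $[0,\e^{-\theta}]$, for every $\theta<2$. In particular, it relaxes to the solution of the stationary Boltzmann equation and stays there for polynomially many mean free times. The escape of particles keeps all collision clusters small during this time, and molecular chaos then follows from velocity averaging.

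\section{Introduction}
A rarefied gas in a bounded open convex set $\Omega\subset\R^3$, fed by reservoirs at the boundary, is described by the Boltzmann equation
\begin{align}\label{B}
\left\{
\begin{array}{l}
\partial_tf+v\cdot\nabla_xf=\alpha Q(f,f),\qquad t>0,\ x\in\Omega,\ v\in\R^3,\\
f|_{\Sigma_-}=g,\qquad f|_{t=0}=f_0.
\end{array}\right.
\end{align}
Here $1/\alpha$ is the Knudsen number, and $\Sigma_-=\{(x,v):x\in\partial\Omega,\ v\cdot n(x)<0\}$, where $n$ is the outer normal. The collision operator is
\begin{align*}
Q(f,f)(v)=\int_{\R^3\times\mathbb S^2}B\,\big(f(v')f(v'_*)-f(v)f(v_*)\big)\,dv_*d\omega,\qquad B=((v-v_*)\cdot\omega)_+,
\end{align*}
with $v'=v-((v-v_*)\cdot\omega)\omega$ and $v'_*=v_*+((v-v_*)\cdot\omega)\omega$. The steady flows solve
\begin{align}\label{SB}
v\cdot\nabla_xF=\alpha Q(F,F),\qquad F|_{\Sigma_-}=g.
\end{align}
Put $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. We assume that $f_0$ and $g$ are measurable and that, for some $c_0>0$,
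\begin{align}\label{H}
0\le f_0\le M,\qquad c_0\one_{\{1\le|v|\le2\}}\le g\le M.
\end{align}

We now describe the particle system. A \emph{line} is a free motion $\ell(t)=y+tv$, and we write $d\ell=dy\,dv$. By convexity, a line which meets $(0,\infty)\times\Omega$ enters it only once, at a time $\tau(\ell)\ge0$. Let $h(\ell)$ be the value of $f_0$ or of $g$ at the point of entry, and let $h=0$ on all other lines. In the Boltzmann-Grad scaling
\begin{align*}
\mu\e^2=\alpha,
\end{align*}
let $\eta$ be a Poisson process of lines with intensity $\mu h(\ell)d\ell$, conditioned on the points $\ell(0)\in\Omega$ being at mutual distances larger than $\e$. Thus the initial state is the usual grand canonical one, and the reservoirs emit particles at the rate $\mu g|v\cdot n|\,dt\,dS\,dv$.

For each $\ell\in\eta$, a sphere of diameter $\e$ and velocity $v$ is placed at $\ell(\tau(\ell))$ at time $\tau(\ell)$. If it would overlap a sphere already present, it is \emph{rejected} instead. The spheres move freely and collide elastically, and a sphere is removed when its centre leaves $\Omega$. As for a closed system \cite{Al,CIP}, grazing collisions and simultaneous events at positive times have probability zero, so the dynamics is almost surely defined for all times. Denote the empirical measure by
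\begin{align*}
\pi^\e_t=\frac1\mu\sum_i\delta_{(x_i(t),v_i(t))}.
\end{align*}

Equations (\ref{B}) and (\ref{SB}) are understood in integrated form along almost every line. Their solutions are sought below the function
\begin{align*}
\Phi(v)=2M(v)w(v),\qquad w(v)=1+|v|^{-1}.
\end{align*}

\begin{thm}\label{THM}
There is $\alpha_0=\alpha_0(\Omega,c_0)>0$ such that the following holds under (\ref{H}) for $0<\alpha\le\alpha_0$. The problems (\ref{B}) and (\ref{SB}) have unique solutions with $0\le f,F\le\Phi$, and $\|f(t)-F\|_{L^1}\le C(1+t)^{-2}$. For every $0<\theta<2$ and every $\varphi\in C_c(\Omega\times\R^3)$,
\begin{align}\label{T1}
\sup_{0\le t\le\e^{-\theta}}\Big|\langle\pi^\e_t,\varphi\rangle-\int f(t)\varphi\,dxdv\Big|\longrightarrow0
\end{align}
in probability as $\e\to0$. Consequently, if $t_\e\to\infty$ and $t_\e\le\e^{-\theta}$, then in probability
\begin{align}\label{T2}
\sup_{t_\e\le t\le\e^{-\theta}}\Big|\langle\pi^\e_t,\varphi\rangle-\int F\varphi\,dxdv\Big|\longrightarrow0.
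\end{align}
\end{thm}

\begin{re}
After a change of units, (\ref{H}) covers all Maxwellian reservoirs with bounded mean velocity whose density and temperature lie between positive constants. Their variation along $\partial\Omega$ need not be small. The gas has $N\sim\e^{-2}$ particles, and its collision frequency does not decay in time. So (\ref{T2}) covers $N^{1-\delta}$ mean free times for any $\delta>0$.
\end{re}

\begin{re}
The limits $t\to\infty$ and $\e\to0$ are taken together. We do not prove that the invariant measure at fixed $\e$ concentrates on $F$, and we do not treat small Knudsen numbers.
\end{re}

We recall what is known. Lanford \cite{La} derived the Boltzmann equation from hard spheres for a fraction of the mean free time, see also \cite{CIP,GST}. Illner and Pulvirenti \cite{IP} reached all times for a small cloud dispersing in vacuum, where the collisions die out. Close to equilibrium, linear equations have been derived on slowly diverging time intervals with the help of the invariant measure, cf.\ \cite{BGS,ICM}. Deng, Hani and Ma \cite{DHM} derived the nonlinear equation for large data as long as its solution stays regular; see \cite{Bou} for an exposition and \cite{DJW} for short-range potentials. For global solutions, their proof reaches times of the order of a power of $\log|\log\e|$, and they ask whether this can be improved.

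Less is known for a gas driven by its boundary, a problem raised for instance in \cite{ICM}. The stationary equation itself has been solved in perturbative regimes, see \cite{EGKM,CHKS} and their references. At the particle level, Le Bihan \cite{LB} proved a short-time theorem with diffusely reflecting walls. Stationary kinetic equations were obtained at large mean free path by Caprino and Pulvirenti \cite{CP} for a one-dimensional model, and by Caprino, Pulvirenti and Wagner \cite{CPW} for delocalized collisions. These two works do treat the invariant measure, but their collisions are random.

This leaves the question whether (\ref{SB}) describes a Newtonian gas over the very many mean free times during which a steady flow is observed. Theorem \ref{THM} answers it at large Knudsen number. We know of no earlier derivation of the nonlinear equation, for deterministic hard spheres without external force, which holds for a number of mean free times that is a power of $\e^{-1}$.

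The mechanism is that the escape through $\partial\Omega$ damps the growth of collision clusters. This damping degenerates at $v=0$, since a sphere of speed $|v|$ may stay for a time $|v|^{-1}$. The singularity is integrable when the velocity comes from a collision with an independent particle, but a recollision provides no such integration. We therefore prove two things together: no cluster has more than a bounded number of recollisions, and no sphere flies freely for longer than $|\log\e|^5$. We then identify the limit by compactness, without summing a Duhamel series.

Several tools come from earlier work. Clusters of real trajectories go back to Sinai, and were used for the short-time limit in \cite{BGSS}. From the cutting method of \cite{DHM} we take the integration of a collision diagram vertex by vertex in both time directions, the gain from two adjacent vertices, the separate treatment of nearly coincident particles, and the use of \cite{BFK} to limit recollisions. We prove all the versions that we need. Velocity averaging was used to obtain molecular chaos for stochastic particles by Rezakhanlou \cite{Re}.

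Section 2 introduces collision diagrams and proves a combinatorial lemma. Section 3 contains the estimates on the clusters, and Section 4 the passage to the limit. The constants $C$ and $c$ depend only on $\Omega$, and $\alpha$ is small in terms of $\Omega$ and $c_0$. The letter $P$ denotes a quantity bounded by a power of $|\log\e|$, with an exponent that may depend on $\theta$. We always take $\e$ small in terms of all fixed parameters.

\section{Preliminaries}
Fix $0<\theta<2$ and $0<\gamma<(2-\theta)/7$, and set
\begin{align*}
\lambda=|\log\e|,\quad T=2\e^{-\theta},\quad D=\lambda^5,\quad V=\lambda^3,\quad\sigma=\e^{1-\gamma},\quad L={\rm diam}\,\Omega.
\end{align*}
An event has \emph{overwhelming probability} if its complement has probability $O(\e^j)$ for every $j$.

On finite sets of lines, let $\Lambda(dA)=\sum_{k\ge1}\frac1{k!}\prod_{i\le k}\mu h(\ell_i)d\ell_i$. The multivariate Mecke formula \cite[Chapter 4]{LP} gives, for $Y\ge0$,
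\begin{align}\label{Mecke}
\E\sum_{A\subset\eta}Y(A,\eta\setminus A)=\int\E\big[Y(A,\eta)\one_{\{A\cup\eta\ {\rm has\ no\ overlap\ at}\ t=0\}}\big]\Lambda(dA).
\end{align}
If $N_t$ is a counting process with continuous compensator $R_t$, then $e^{N_t-2R_t}$ is a supermartingale. Hence
\begin{align}\label{count}
\mathbb P\big(N_t\ge2b+\lambda^2\ \mbox{and}\ R_t\le b\ \mbox{for some}\ t\big)\le e^{-\lambda^2}.
\end{align}
We also use the theorem of Burago, Ferleger and Kononenko \cite{BFK}: the total number of collisions among $p$ identical hard spheres in $\R^3$ is bounded in terms of $p$ alone.

\medskip
Two lines whose distance drops below $\e$ collide at the first time $s\in\R$ at which it equals $\e$, and produce two outgoing lines. This map is a bijection of the set of such pairs, and it preserves $M(v)M(v_*)d\ell\,d\ell_*$. Let $\ell$ be any one of the four lines. The other line $\ell_*$ on the same side of the collision passes through $\ell(s)+\e\omega$ in the incoming case, and through $\ell(s)-\e\omega$ in the outgoing case. In both cases
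\begin{align}\label{kick}
\mu M(v_*)d\ell_*=\alpha M(v_*)B\,ds\,d\omega\,dv_*.
\end{align}
We call the three lines other than $\ell$ its \emph{companions}. They have velocities $v_*,v',v'_*$, and at time $s$ they are within $\e$ of $\ell(s)$.

Under the measure $M(v_*)B\,d\omega\,dv_*$, the velocity $u$ of each companion has a density, and
\begin{align}\label{dens}
\mbox{this density is at most }P/|u-v|\quad\mbox{for }|u|,|v|\le V.
\end{align}
This is clear for $v_*$. For $v'=v-B\omega$, integrate over the part of $v_*$ orthogonal to $\omega$ and use $B\,dB\,d\omega=dv'/|v'-v|$. Finally, write
\begin{align*}
v',v'_*=\tfrac12(v+v_*)\pm R\xi,\qquad R=\tfrac12|v-v_*|,\qquad\xi\in\mathbb S^2.
\end{align*}
Then $B\,d\omega=\frac12R\,d\xi$, so $v'_*$ and $v'$ have the same law. It follows from (\ref{dens}) that $u$ lies within distance $\delta$ of a given plane, with $|u|\le V$, on a set of measure at most $P\delta$.

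One of $|v'|$ and $|v'_*|$ is at least $R$, and the mean of $1/|v'|$ over $\xi$ is at most $1/R$. Hence $\int Bw(v')w(v'_*)d\omega\le C(R+R^{-1})$. Since $|v|^{-2}$ is locally integrable in $\R^3$, we obtain
\begin{align}\label{weight}
\int M(v_*)B\,w(v_*)\big[w(v_*)+w(v')w(v'_*)\big]d\omega\,dv_*\le C(1+|v|).
\end{align}

\medskip
A \emph{diagram} $G$ is a finite set of vertices, each with two numbered incoming legs and two numbered outgoing legs. Some outgoing legs are glued to incoming legs to form directed \emph{edges}, and the other legs are \emph{free}. Directed cycles and double edges are not allowed. The \emph{trivial} diagram is a single free leg. For connected $G$, let $k(G)$ be the number of vertices and $r(G)$ the number of independent undirected cycles. A set of vertices is identified with the diagram that it induces.

A \emph{realization} of $G$ assigns a line to each edge and each free leg, so that each vertex $a$ is a collision, at a time $t_a$. It is determined by the lines on the free incoming legs. Let $\nu_G$ be the measure $\prod\mu M(v)d\ell$ on these lines, restricted to those which give a realization. Applying the collisions one at a time, we see that $\nu_G$ is also the same product over the free outgoing legs.

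A realization is \emph{admissible} if all speeds are at most $V$, all collisions occur during $[0,T]$ with both centres in $\Omega$, and the time increases along each edge by an amount in $(0,D]$. We distinguish the following kinds of edges.
\begin{itemize}
\item An edge is \emph{short} if this amount is at most $\sigma$, and \emph{long} otherwise.
\item An edge is \emph{direct} if it is the only directed path between its ends.
\item Let $e$ be a short direct edge with ends $a$ and $d$, taken in either order, and let $m$ be the other leg of $d$ on the same side as $e$. Then $e$ is \emph{degenerate} if the velocity of $m$ is within $\e^{1-2\gamma}$ of the velocity of some leg of $a$.
\end{itemize}

The collisions of the gas up to time $t$, joined by the free flights between them, form a realized diagram. Its connected components are the \emph{clusters} at time $t$. An accepted sphere which has had no collision is a trivial cluster. Spheres which have left $\Omega$ remain members of their clusters. By (\ref{Mecke}) and $h\le M$, the intensity of the clusters with diagram $G$ is at most $\nu_G$.

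\medskip
We shall integrate $\nu_G$ along an \emph{ordering}, which builds $G$ in steps. If $S$ is the set already built, a step adds one of the following:
\begin{itemize}
\item an \emph{initial} vertex, which has no edge to $S$;
\item a \emph{simple} vertex, which is attached to $S$ by exactly one edge;
\item a \emph{closing} vertex, which has exactly two edges to $S$, both incoming or both outgoing;
\item a \emph{bridge}, that is, an induced path $a_1\to a_2\to a_3$ whose only edges to $S$ are one edge entering $a_1$ and one edge leaving $a_3$.
\end{itemize}
A simple vertex $a$ is \emph{good} in either of two cases. The first is that it is attached by a short edge. The second is that some closing vertex $d$ has $a$ as the later built of its two neighbours, and the edge $ad$ is long or direct.

A set $S$ is \emph{convex} if it contains every directed path with both ends in $S$. The edges between a convex set and an outside vertex are all on the same side of that vertex.

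\begin{lem}\label{L1}
Let $G$ be connected and admissibly realized. Any ordering of a nonempty convex set extends to $G$ by simple and closing steps, through convex sets. If we start from one vertex, this can be done so that every maximal run of closing steps is immediately preceded by a good vertex.
\end{lem}
\begin{proof}
Let $S\ne G$ be convex. If some outside vertex has two edges to $S$, add it. This preserves convexity, since both legs on one side of that vertex lead to $S$. Otherwise, add the earliest outside vertex $a$ which receives an edge from $S$. A directed path from $S$ to $a$ cannot contain another outside vertex, because the first such vertex would be earlier than $a$. There is also no directed path from $a$ to $S$. So $S\cup\{a\}$ is convex. If no outside vertex receives an edge from $S$, reverse the direction of time.

Now start from one vertex. As there are no double edges, the first vertex $d$ of a run follows a simple vertex $a$. Let $S$ be the set built before $a$. Then $d$ has one edge to $a$ and one edge $m$ to $S$. By symmetry, assume that both enter $d$.

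Suppose that $ad$ is short and not direct. A second directed path from $a$ to $d$ consists of short edges and ends with $m$, so it meets $S$. By convexity, the edge which attaches $a$ to $S$ must then be outgoing from $a$. It is therefore the first edge of this path, and it is short. So $a$ is good in all cases.
\end{proof}

A single run can close many cycles, so Lemma \ref{L1} need not give many good vertices. One bridge is enough to correct this.

\begin{lem}\label{L2}
For every integer $q\ge1$ there is $\Gamma=\Gamma(q)$ with the following property. Every admissible cluster with $r>\Gamma$ has an ordering with at least $q$ good vertices, at most two initial vertices and at most one bridge. The bridge, if present, is a convex set.
\end{lem}
\begin{proof}
Take the ordering of Lemma \ref{L1} from one vertex. We may assume that it has fewer than $q$ good vertices, and hence fewer than $q$ runs. Each closing step increases $r$ by one. Let $N(R)$ be an increasing function, to be chosen large in terms of $R$ and $q$. Put $R_0=0$, $R_{j+1}=R_j+N(R_j)$ and $\Gamma=R_q$. Then some run starts from a connected convex set $S$, with $r(S)=R$ say, and has more than $N(R)$ vertices.

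By symmetry, assume that at least half of them are added through their incoming edges. Call these $d_1,d_2,\dots$, in their order of addition. The other vertices of the run use up both outgoing legs when they are added. So the edges entering $d_i$ come from $S\cup\{d_1,\dots,d_{i-1}\}$, and all these sets are convex.

Let $p$ be the number of edges from $S$ to the $d_i$. The collisions $d_i$ lie on $p$ pieces of real trajectories, which we start just before their first collision $d_i$ and stop just after their last. Between consecutive times at which a piece starts or stops, these pieces form an isolated system of at most $p$ hard spheres. By \cite{BFK}, the number of the $d_i$ is bounded in terms of $p$. Call a vertex of $S$ \emph{marked} if it sends an edge to some $d_i$. The number $n\ge p/2$ of marked vertices is thus as large as we wish when $N(R)$ is large.

\emph{Choice of a path.} Fix a rooted spanning tree of $S$. Descend from the root, always entering the subtree with the most marked vertices, until no marked vertex remains below. This gives a path $\Pi$. Project each vertex of $S$ to the nearest vertex of $\Pi$ in the tree, and call the projections of marked vertices \emph{active}. During the descent, the number of marked vertices in the current subtree changes only at active vertices, and there from $n'$ to at least $(n'-1)/4$. So there are at least $\log_4(n+1)$ active vertices.

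The set $S$ has $R$ edges outside the tree. It has at most $q+2R$ short edges, because each of its edges attaches either a simple or a closing vertex. Remove from $\Pi$ its two ends and the projections of the ends of all these edges. If $N(R)$ is large, there remains a subpath $I_1$ with at least $3^{q+2}$ active vertices.

For a subpath $I\subset I_1$, let $H(I)$ be the set of vertices which project to $I$. It is a tree, and it is joined to the rest of $S$ only by the two edges of $\Pi$ at the ends of $I$. Every edge of $S$ which touches $H(I)$ is long.

Given $I_j$, let $b_j$ be the first $d_i$ which receives an edge from $H(I_j)$. Remove from $I_j$ the projections of the one or two vertices of $H(I_j)$ which send edges to $b_j$. At most three subpaths remain. Let $I_{j+1}$ be the one with the most active vertices. This defines $b_1,\dots,b_q$, with strictly increasing indices in the sequence $(d_i)$, and $I_{q+1}$ has at least three vertices.

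\emph{The new ordering.} First build $S\setminus H(I_1)$, applying Lemma \ref{L1} to each of its at most two components. Add the $d_i$ which precede $b_1$. Then do the following for $j=1,\dots,q$.
\begin{itemize}
\item Add $H(I_j)\setminus H(I_{j+1})$, moving inwards from the ends of $I_j$ and then along the branches. These steps are simple, since no $d_i$ built so far is adjacent to $H(I_j)$.
\item Add $b_j$ and, if $j<q$, the $d_i$ between $b_j$ and $b_{j+1}$. These steps are closing.
\end{itemize}
The later built neighbour $a$ of $b_j$ lies in $H(I_j)\setminus H(I_{j+1})$. Suppose that $ab_j$ is short and not direct. A second directed path from $a$ to $b_j$ starts with a short edge, which must therefore leave $S$. By convexity of $S\cup\{d_1,\dots,b_j\}$, this edge ends at some $d_i$ preceding $b_j$. This contradicts the choice of $b_j$. So $a$ is good, and we have obtained $q$ distinct good vertices.

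It remains to add $I_{q+1}$. If at one of its vertices both edges of $\Pi$ are on the same side, add the other vertices from the two ends, and add this one last, as a closing vertex. Otherwise $\Pi$ is directed along $I_{q+1}$, and we add the last three vertices as a bridge. The bridge is convex, because $S$ is convex and a branch can be left only through the edge by which it was entered. Add the branches of $H(I_{q+1})$ by simple steps. We have now built the convex set $S\cup\{d_1,\dots,b_q\}$, and Lemma \ref{L1} completes the ordering.
\end{proof}

\section{Uniform Estimates}
In this section we show that the clusters stay small up to time $T$. Fix $q=\lceil40/\gamma\rceil$ and $\Gamma=\Gamma(q)$. An admissible realization of a connected diagram is \emph{tame} if $k\le\lambda^2$ and one of the following holds: $r=0$; or $r\le\Gamma$ and no edge is degenerate.

Consider a connected diagram $G$, with a given set of short edges and a given ordering. Put $w_D=\min(w,D)$. For a built set $S$, let $W_S$ be the product of $w_D(v)$ over the edges between $S$ and its complement, so that $W_\emptyset=W_G=1$. We say that a step from $S$ to $S'$ \emph{costs} $b$ if the measure $W_{S'}\nu_{S'}$, restricted by the constraints used at that step, projects to at most $bW_S\nu_S$. The $\nu_G$-measure of the realizations which satisfy all the constraints is at most the product of the costs.

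A simple or closing vertex has only free legs on one side in $S'$. We use whichever of the two representations of $\nu_{S'}$ is based on the other side. Then a simple step is an integration against (\ref{kick}), and a closing step introduces no new variable. For admissible realizations, this gives the following costs.

\emph{A simple vertex costs $C\alpha$.} Let it be attached along a line of velocity $v$. Its time ranges over an interval of length at most $\min(2D,L/|v|)$. By (\ref{weight}), the integral of the three new weights is at most
\begin{align*}
C\alpha(1+|v|)\min(2D,L/|v|)\le C\alpha\,w_D(v).
\end{align*}

\emph{A closing vertex costs $D^2$}, since it creates at most two new weights.

\emph{An initial vertex costs $C\alpha\mu T$.} We integrate over one of its lines, and use (\ref{kick}) and (\ref{weight}) for the others.

\emph{A good vertex costs $P\e^\gamma$ if no edge is degenerate.} Bound the new weights by $D^3$. If the vertex $a$ is attached by a short edge, its time $s$ ranges over an interval of length $\sigma\le\e^\gamma$.

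Otherwise, let $\ell$ be the line along which $a$ is attached, and let $m$ be the line from the other neighbour of the closing vertex $d$. Both lines are already fixed. Denote their velocities by $v$ and $v_m$, and put $z(s)=\ell(s)-m(s)$. The edge $ad$ carries a companion of $\ell$, with velocity $u$ say, which is at distance $\e$ from $m$ at time $t_d$. Hence
\begin{align*}
|z(s)+(t_d-s)(u-v_m)|\le2\e.
\end{align*}
If $ad$ is long, then $u$ is within $2\e/\sigma=2\e^\gamma$ of $v_m+\R z(s)$, and we apply (\ref{dens}). If $ad$ is short and direct, then $|z(s)|\le P\sigma$, and $|v-v_m|>\e^{1-2\gamma}$ because $ad$ is not degenerate. So $s$ lies in an interval of length $P\e^\gamma$.

\emph{A sound bridge costs $P\e^{-30}$.} Let $\ell_0,\dots,\ell_3$ be the successive lines of the directed path through the bridge, with velocities $u_0,\dots,u_3$. We call the bridge \emph{sound} if
\begin{align*}
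|\det(u_1-u_0,u_2-u_1,u_3-u_2)|\ge\e^{15}\qquad\mbox{and}\qquad M(u_3)\ge\e^{15}.
\end{align*}
In $S$, the line $\ell_3$ is on a free incoming leg and has the measure $\mu M(u_3)d\ell_3$. The line $\ell_0$ does not depend on it, since $G$ has no directed cycle. In $S'$, the line $\ell_3$ is obtained from $\ell_0$ by three integrations (\ref{kick}), at times $s_1,s_2,s_3$, and
\begin{align*}
\ell_3(0)=\ell_0(0)+\sum_{i=1}^3s_i(u_{i-1}-u_i)+\e\zeta,
\end{align*}
where $\zeta$ depends only on the three angles. Change variables from $(s_1,s_2,s_3)$ to $\ell_3(0)$, and use (\ref{dens}) three times. The resulting measure on $\ell_3$ is at most $P\e^{-15}d\ell_3\le P\e^{-30}\mu M(u_3)d\ell_3$. The new weights are at most $D^6$.

\medskip
Two kinds of realizations were left out, and we estimate them with other orderings.

If an edge $ad$ is degenerate, then $\{a,d\}$ is convex. We start with $a$, add $d$, and continue by Lemma \ref{L1}. In the step which adds $d$, the time lies in an interval of length $\sigma$, and $v_*$ lies in four balls of radius $\e^{1-2\gamma}$. This step costs $P\e^{4-7\gamma}$.

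If a convex bridge is not sound, we start with its three vertices and continue by Lemma \ref{L1}. When the determinant is small, one of $u_1,u_2,u_3$ is within $\e^5$ of the affine hull of the preceding velocities, and we gain $P\e^5$ by (\ref{dens}). When $M(u_3)$ is small, we gain $P\e^{15}$ by starting from $\ell_3$.

Now let $k\le2\lambda^2+1$ and $r\le2\Gamma+1$. There are at most $C^k$ tree diagrams with $k$ vertices. Hence there are at most $PC^k$ choices of $G$ and of its short edges. All our orderings have at most $r+1$ closing vertices, and we treat at most $q$ vertices as good. So all but a bounded number of steps cost $C\alpha$. By Lemma \ref{L2}, the expected number of admissible clusters in this range which are not tame is at most
\begin{align}\label{bad}
P\big[\mu T\,2^{-\lambda^2}+\mu T\e^{4-7\gamma}+\mu T\e^5+(\mu T)^2\e^{\gamma q-30}\big].
\end{align}
This tends to zero, because $\mu T\le\e^{-2-\theta}$ and $\theta+7\gamma<2$.

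For tame realizations, we start Lemma \ref{L1} from any vertex $a$ and any leg $e$ of $a$. If $r\ge1$, there is at least one good vertex. Let $\ell_e$ be the line on $e$ and $v_e$ its velocity. Put $w_e=w(v_e)$ if $e$ belongs to an edge, and $w_e=1$ if $e$ is free. Put $Z_G=2^k$ if $r=0$, and $Z_G=2^k\e^{-\gamma/2}$ if $r\ge1$. For any function $\psi\ge0$ of a line and a time, the costs above give
\begin{align}\label{master}
\sum_GZ_G\int_{\rm tame}\sum_{(a,e)}\frac{\psi(\ell_e,t_a)}{w_e}\,d\nu_G
\le C\alpha\mu\iint_{\ell(s)\in\Omega}M(v)(1+|v|)\psi(\ell,s)\,ds\,d\ell .
\end{align}
A standard moment argument turns such bounds into bounds on the gas.

\begin{lem}\label{L3}
Let $0\le\phi\le b$ be a function of tame realizations, including trivial ones, and let $\bar\phi=\sum_G\int\phi\,d\nu_G$. With overwhelming probability, uniformly in $\phi$, the sum of $\phi$ over the tame clusters at time $t$ is at most $2\bar\phi+2b\lambda^2$ for all $t$.
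\end{lem}
\begin{proof}
We may assume $\bar\phi>0$. Let $n=\lceil\lambda^2\rceil$. Sum the product of the values of $\phi$ over all ordered $n$-tuples of realizations whose incoming lines are distinct elements of $\eta$. By (\ref{Mecke}), this sum has expectation at most $\bar\phi^{\,n}$. Distinct clusters at a given time are disjoint. So if their total exceeds $2\bar\phi+nb$ at some time, the sum exceeds $(2\bar\phi)^n$. This has probability at most $2^{-n}$.
\end{proof}

Let $t_*$ be the first time at which a cluster is not tame or a sphere has flown freely in $\Omega$ for a time $D$. Put $t_*=T$ if this does not happen before $T$.

We first count the rejections. Let $N_\partial(t)$ be the number of centres within $\e$ of $\partial\Omega$, and let $J=[n,n+1]$ with $n$ an integer. For a pair $(a,e)$ with $t_a$ within $D$ of $J$, take the time in $J$ which $\ell_e$ spends in this layer, and let $\phi$ be the sum over such pairs. For a trivial diagram, use its only line. The layer has volume at most $C\e$, so (\ref{master}) gives $\bar\phi\le P\mu\e$. Also $\phi\le P$. With overwhelming probability, therefore,
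\begin{align}\label{layer}
\int_{J\cap[0,t_*)}N_\partial(t)\,dt\le P\mu\e\qquad\mbox{for all }n\le T.
\end{align}
By convexity, a sphere blocks an area at most $4\pi\e^2$ of $\partial\Omega$. So rejections occur at a rate at most $C\mu\e^2N_\partial(t)$. By (\ref{count}), with overwhelming probability each $J\cap[0,t_*)$ contains at most $P\mu\e$ rejections.

\medskip
Next we exclude long flights. Let $J'=[n,n+D/2]$, and let $m$ be a fixed line which stays in $\Omega$ during $J'$. Its speed is at most $2L/D$. Call a line $\ell$ a \emph{probe} if $1\le|v|\le2$, if it enters through $\partial\Omega$ during $J'$, and if
\begin{align*}
\ell(t)\in\Omega\quad\mbox{and}\quad|\ell(t)-m(t)|\le\e/2\qquad\mbox{for some }t\in J'\mbox{ with }t\ge\tau(\ell)+c.
\end{align*}
Every point of $\Omega$ is the vertex of a cone of fixed height and opening contained in $\Omega$. So, for small $c$, the lines which satisfy these conditions at a given $t\in[n+L+1,n+D/2]$ have Lebesgue measure at least $c\e^3$. One line satisfies them for a time at most $2\e$. The Lebesgue measure $\beta_0$ of the set of probes is therefore at least $c\e^2D$. The number of probes in $\eta$ is Poisson with mean
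\begin{align*}
\beta\ge c_0\mu\beta_0\ge cc_0\alpha\lambda^5.
\end{align*}
Each of the following holds with overwhelming probability.
\begin{itemize}
\item There are at least $3\beta/4$ probes.
\item Before $t_*$, at most $\beta/4+4\lambda^4$ probes collide. To see this, let $\phi$ count the probes among the incoming free lines of a nontrivial realization. Then $\phi\le\lambda^2+1$, and (\ref{master}) gives $\bar\phi\le C\alpha\mu\beta_0\le\beta/8$ if $\alpha\le cc_0$. Now apply Lemma \ref{L3}.
\item Before $t_*$, at most $\lambda^2+2$ probes are rejected. Indeed, for a given time and point of entry, the velocity of a probe lies within $C\e$ of a straight line. So the flux of probes per unit area is at most $C\mu\e^2$. By (\ref{layer}), the compensator of their rejections is at most $P\mu\e^3\le1$, and (\ref{count}) applies.
\end{itemize}
Thus, if $J'\subset[0,t_*)$, some probe is accepted and does not collide during $J'$. We apply this to all $n\le T$ and to all $m$ in an $\e/4$-net, for the uniform distance on $J'$, of the lines which stay in $\Omega$. There are at most $\e^{-C}$ such choices.

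Suppose that a sphere has flown freely for a time $D$ at $t_*$. During some $J'\subset(t_*-D,t_*)$ it is within $\e/4$ of a line of the net. A probe then comes within $3\e/4$ of it inside $\Omega$. The two spheres are distinct, since their speeds differ, so this is impossible.

Suppose instead that a cluster which is not tame appears at $t_*<T$. With overwhelming probability, all speeds at entry up to time $T$ are at most $\lambda$. The cluster is then formed by one collision from one or two tame clusters, so that $k\le2\lambda^2+1$ and $r\le2\Gamma+1$. Its edges last at most $D$, and its speeds are at most $V$ by conservation of energy. Hence it is counted in (\ref{bad}). We conclude that
\begin{align}\label{stop}
\mathbb P(t_*=T)\longrightarrow1.
\end{align}

\medskip
It remains to count the clusters on the event $t_*=T$. Let $J=[n,n+1]\subset[0,T)$. A cluster at time $n+1$ \emph{visits} $J$ if one of its spheres is in $\Omega$ at some time of $J$. It is \emph{$K$-regular} if $r=0$, it has at most $K$ spheres, they entered at times at least $n+1-K$ with speeds at most $K$, and none of them has been within $\e$ of a rejected entry.

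Take $\psi=w(v)\one_{\{\ell\ {\rm meets}\ \Omega\ {\rm during}\ J\}}$ in (\ref{master}). The right-hand side is at most
\begin{align*}
C\mu\int M(v)(1+|v|)^2w(v)|v|^{-1}dv\le C\mu .
\end{align*}
The trivial diagram also contributes at most $C\mu$. Give each realization which may visit $J$ the weight $k+1$, which bounds its numbers of spheres and of collisions. The total weight is at most $C\mu$. Because of the factor $Z_G$, the part with $r\ge1$ is $o(\mu)$, and the part with $k>R$ is at most $CR2^{-R}\mu$.

For a fixed tree, our bound is $\mu$ times the mass of a finite measure on the velocities and angles. This measure does not depend on $\e$ or $n$ if we use $w$ in place of $w_D$, and under it the velocity of every leg has a density. So the trees with $k\le R$ and with some speed outside $[1/R',R']$ contribute an arbitrarily small multiple of $\mu$ when $R'$ is large.

In the remaining clusters every flight lasts at most $LR'$, so all spheres entered after the time $n-(3R+1)LR'$. At most $P\mu\e$ of these clusters are involved in a rejection, since a point is within $\e$ of a bounded number of centres.

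We apply Lemma \ref{L3} to these estimates. We also apply it to the number of collisions in an interval $I$ of length $\e$, using $\psi=w(v)\one_I(s)$. Together with (\ref{stop}), this proves the following.

\begin{pro}\label{P}
There are numbers $\delta_K\to0$ such that, for each $K$, the following holds with probability tending to one, simultaneously for all $J=[n,n+1]\subset[0,T)$.
\begin{enumerate}
\item[(i)] At most $C\mu$ spheres are present during $J$, and at most $P\mu\e$ are rejected.
\item[(ii)] Every interval $I\subset J$ contains at most $C\mu(|I|+\e)$ collisions.
\item[(iii)] The clusters which visit $J$ and are not $K$-regular contain at most $\delta_K\mu$ spheres and collisions in total.
\end{enumerate}
\end{pro}

\section{The Proof of Theorem \ref{THM}}
We compare the gas with a random density which satisfies a transport equation. In this section, $C_K$ may depend on $K$, on $\alpha$ and on the test function.

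A finite set $A$ of lines is \emph{small at time $t$} if it has the following two properties. First, it has at most $K$ elements, with speeds at most $K$ and entry times in $[t-K,t)$. Second, when $A$ evolves alone, there is no initial overlap and no rejection, and just before $t$ its spheres form one cluster with $r=0$.

The sets which are small at some time of a given bounded interval have $\Lambda$-measure at most $C_K\mu$. On these sets, the line of any given leg has a density at most $C_K\mu$. Both facts follow by integrating the tree from that leg, since all speeds and durations are bounded.

Two sets of lines, each evolving alone, \emph{touch} at time $s$ if a centre or an attempted entry of one is then within distance $\e$ of a centre or an attempted entry of the other. Until they touch, the motion of their union is the superposition of their motions. A cluster $A\subset\eta$ which has not been involved in a rejection has not touched $\eta\setminus A$.

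Let $A$ be small at some time before $T$, and let $i$ be one of its spheres. Let $\ell_{A,i}$ be the line of $i$ after the $|A|-1$ collisions of the tree. Let $I(A,i)$ be the set of times $t$ at which $A$ is small, $i$ is in $\Omega$, and $A$ has not touched $\eta$ before $t$. This set is an interval. The image of $\Lambda$ under $(A,i)\mapsto\ell_{A,i}$ is absolutely continuous. So we can disintegrate the measure on pairs $(A,i)$ as $\mu\,d\ell\,\kappa(\ell;dA,di)$, and define
\begin{align*}
\rho_K(t,\ell(t),v)=\int\one_{I(A,i)}(t)\,\kappa(\ell;dA,di).
\end{align*}
Thus $\rho_K$ is the density of spheres in the small clusters which could be added to the given gas without disturbing it. It increases with $K$, and it vanishes unless $x\in\Omega$ and $|v|\le K^{3/2}$. By (\ref{master}) for a free leg,
\begin{align}\label{rho1}
0\le\rho_K\le M+C\alpha M(1+|v|)|v|^{-1}\le\Phi .
\end{align}
Along each line, $\rho_K$ is a mixture of indicators of intervals. Hence
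\begin{align}\label{rho2}
(\partial_t+v\cdot\nabla_x)\rho_K\ \mbox{ is a measure of total variation at most $C_K$ per unit time.}
\end{align}

We call $U=A\cup A'$ a \emph{merging set} if $A$ and $A'$ first touch by a collision, at a time $t(U)$ at which both are small. The two facts above on measures and densities hold for merging sets too.

\begin{lem}\label{L4}
Let $\psi$ be a bounded function. Assume that it is supported either on the sets which are small at a fixed time $t$, in which case we put $t(U)=t$, or on the merging sets with $t(U)$ in an interval of fixed length. Let
\begin{align*}
Y(U,\eta)=\psi(U)\one_{\{U\ {\rm does\ not\ touch}\ \eta\ {\rm before}\ t(U)\}}.
\end{align*}
Then
\begin{align*}
\E\Big|\sum_{U\subset\eta}Y(U,\eta\setminus U)-\int Y(U,\eta)\Lambda(dU)\Big|^2\le C_K\mu .
\end{align*}
\end{lem}
\begin{proof}
The sets which contribute to the sum are clusters of the gas, with at most $2K$ spheres. Two of them are disjoint or nested. So the pairs with a common line contribute at most $C_K\mu$ to the expected square of the sum.

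Put $Y(U,\eta')=0$ if $\eta'$ has an initial overlap. By (\ref{Mecke}), all the other terms add up to
\begin{align*}
\iint\E\Big[\big(Y(U,\eta\cup U')-Y(U,\eta)\big)\big(Y(U',\eta\cup U)-Y(U',\eta)\big)\Big]\Lambda(dU)\Lambda(dU').
\end{align*}
Say $t(U)\le t(U')$, and suppose that $U$ and $U'$ do not touch each other before $t(U)$. If neither touches $\eta$ before $t(U)$, the first factor is zero. Otherwise, the one which touches $\eta$ first does so also in the presence of the other, and both terms of its factor are zero.

So only the pairs which touch each other contribute. For these, a line of $U'$ comes within $\e$ of a line of $U$ during a bounded interval. They have measure at most $C_K\mu\cdot\mu\e^2\le C_K\mu$.
\end{proof}

Let $\varphi\in C^1_c(\R\times\R^3\times\R^3)$. Its jump in a collision is
\begin{align*}
\Delta_\e\varphi=\varphi(t,x,v')+\varphi(t,x+\e\omega,v'_*)-\varphi(t,x,v)-\varphi(t,x+\e\omega,v_*).
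\end{align*}
In the first case of Lemma \ref{L4}, let $\psi(U)$ be the sum of $\varphi$ over the spheres of $U$ present at time $t$. Then $\int Y\,d\Lambda=\mu\int\rho_K(t)\varphi(t)\,dxdv$. In the second case, let $\psi(U)$ be the jump at the merging collision. We claim that
\begin{align}\label{pair}
\int Y\,d\Lambda=\frac{\alpha\mu}2\int B\,\Delta_\e\varphi\,\rho_K(t,x,v)\rho_K(t,x+\e\omega,v_*)\,dt\,dx\,dv\,dv_*d\omega+o(\mu),
\end{align}
uniformly in $\eta$ and under translations of $\varphi$ in time.

Indeed, write $\Lambda(dU)=\frac12\Lambda(dA)\Lambda(dA')$ and use the change of variables in (\ref{kick}). This gives the displayed integral, except that the integral also includes pairs $A,A'$ which touched earlier. For such a pair, join the two trees at the new collision. There are lines $m$ of $A$ and $m'$ of $A'$ which come within $\e$ of each other and do not both enter the new vertex. Say $m'$ does not.

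Integrate the joined tree from the new vertex, taking $A$ before $A'$. Then $m'$ appears at some vertex $a$ as a companion of a line of velocity $v$. By (\ref{dens}), the velocities $v,v_m,v_{m'}$ are almost surely not collinear. Fix all velocities and angles, and all times except $t_a$. Changing $t_a$ translates $m'$ in the direction $v-v_{m'}$ and leaves $m$ fixed. So $t_a$ is confined to an interval whose length tends to zero with $\e$. Dominated convergence proves (\ref{pair}).

By Lemma \ref{L4} and Chebyshev's inequality, a deviation of size $\delta\mu$ has probability at most $C_K\delta^{-2}\e^2$. By Minkowski's inequality, this remains true in the first case after integration in $t$. Since $\theta<2$, we can sum these probabilities over all integer translations of $\varphi$ by $0\le n\le\e^{-\theta}$.

The same argument compares $\mu^{-1}\sum_{\ell\in\eta}\varphi(\tau(\ell),\ell(\tau(\ell)),v)$ with the corresponding integral against $h\,d\ell$. The lines entering through $\partial\Omega$ are Poisson. The initial lines concern only boundedly many $n$, and they obey the law of large numbers by (\ref{Mecke}), because an added sphere overlaps another one with probability $O(\mu\e^3)$.

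Fix a countable dense family of test functions. By a diagonal argument, there are $K_\e\to\infty$ and events $\mathcal G_\e$ with $\mathbb P(\mathcal G_\e)\to1$ on which the following holds for all $K\le K_\e$. The conclusions of Proposition \ref{P} are valid. Moreover, all the deviations above are at most $\mu/K_\e$, for the first $K_\e$ test functions and all their integer translates by $0\le n\le\e^{-\theta}$. The rest of the proof is deterministic.

\medskip
We now pass to the limit, which also proves existence. Take $\e_j\to0$, realizations in $\mathcal G_{\e_j}$, and integers $n_j\le\e_j^{-\theta}$ such that either $n_j=0$ for all $j$ or $n_j\to\infty$. Move the origin of time to $n_j$. By (\ref{rho1}), along a subsequence every $\rho_K$ converges weakly in $L^2_{\rm loc}$ to some $f_K$. These limits increase to a function $f\le\Phi$.

We use the averaging lemma \cite{GLPS}. It states that if $\rho^j$ and $(\partial_t+v\cdot\nabla_x)\rho^j$ are bounded in $L^2$, and $\chi$ is bounded with compact support, then $\int\rho^j\chi(v)dv$ is relatively compact in $L^2_{\rm loc}$. After a cutoff in time, it applies for each $\delta>0$ to
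\begin{align*}
\frac1\delta\int_0^\delta\rho_K(t+s,x+sv,v)\,ds .
\end{align*}
By (\ref{rho2}), this function differs from $\rho_K$ by at most $C_K\delta$ in $L^1$ per unit time. So the velocity averages of $\rho_K$, which are bounded, converge strongly in $L^2_{\rm loc}$. Approximate $B\Delta_0\varphi$ uniformly on compact sets by finite sums of products of functions of $v$, of $v_*$ and of $(t,x,\omega)$. It follows that the integral in (\ref{pair}) converges to $\int B\,\Delta_0\varphi\,f_K(v)f_K(v_*)$.

If a $K$-regular cluster visits $J$, then all its spheres and collisions during $J$ are counted in the sums of Lemma \ref{L4}. By Proposition \ref{P}(iii), we may therefore let $K\to\infty$, and obtain
\begin{align}\label{lim}
\int\langle\pi^{\e_j}_t,\varphi(t)\rangle dt\to\int f\varphi,\qquad
\frac1\mu\sum_{\rm collisions}\Delta_{\e_j}\varphi\to\frac\alpha2\int B\,\Delta_0\varphi\,f(v)f(v_*)=\alpha\int Q(f,f)\varphi .
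\end{align}
By parts (i) and (ii) of the proposition, these limits extend to all continuous $\varphi$ with compact support.

Let $\varphi\in C_c^1$ be supported in the open set of those $(t,x,v)$ whose line is in $\Omega$ at some later time, this time being positive if $n_j=0$. By convexity, $\varphi$ vanishes on spheres which are leaving $\Omega$. Summing over the trajectories gives
\begin{align*}
\frac1\mu\sum_{\ell\ {\rm accepted}}\varphi(\tau(\ell),\ell(\tau(\ell)),v)+\int\langle\pi^\e_t,(\partial_t+v\cdot\nabla_x)\varphi\rangle dt+\frac1\mu\sum_{\rm collisions}\Delta_\e\varphi=0.
\end{align*}
The rejected lines are negligible by Proposition \ref{P}(i). By (\ref{lim}), along almost every line $f$ takes the prescribed value at entry and has derivative $\alpha Q(f,f)$. So $f$ solves (\ref{B}) if $n_j=0$. If $n_j\to\infty$, it solves the equation with boundary data $g$ for all $t\in\R$.

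For $\varphi\in C^1_c(\Omega\times\R^3)$, Proposition \ref{P} also gives $|\langle\pi^\e_t-\pi^\e_s,\varphi\rangle|\le C_\varphi(|t-s|+\e)$. Hence, in the shifted time,
\begin{align}\label{unif}
\langle\pi^{\e_j}_t,\varphi\rangle\to\int f(t)\varphi\,dxdv\qquad\mbox{locally uniformly in }t.
\end{align}
Since the masses are bounded, this extends to $\varphi\in C_c(\Omega\times\R^3)$.

\medskip
It remains to prove uniqueness. Let $f$ and $\tilde f$ be solutions for $t\ge s$, with boundary data $g$ and with values between $0$ and $\Phi$. Put $\bar f=|f-\tilde f|$. Let $t_+(x,v)\le L/|v|$ be the time which a free particle needs to leave $\Omega$, and set
\begin{align*}
\chi(x,v)=1+(1+|v|)t_+(x,v),\qquad E(t)=\int\chi\bar f(t)\,dxdv .
\end{align*}
Then $1\le\chi\le Cw$ and $v\cdot\nabla_x\chi=-(1+|v|)$. In the equation for $\bar f$, the part of the loss term which is proportional to $\bar f(v)$ has the favourable sign, and so has the boundary flux. Dropping both and using (\ref{weight}), we find
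\begin{align*}
E'+\int(1+|v|)\bar f\le\alpha\int B\,\bar f(v)\Phi(v_*)\big[\chi(v_*)+\chi(v')+\chi(v'_*)\big]\le C\alpha\int(1+|v|)\bar f .
\end{align*}
Thus $E'\le-\frac12\|\bar f\|_{L^1}$ for small $\alpha$. Since $\bar f\le\Phi$, splitting at $|v|=\delta\le1$ gives $E\le C(\delta^{-1}\|\bar f\|_{L^1}+\delta^2)$. Hence $E\le C\|\bar f\|_{L^1}^{2/3}$, so that $E'\le-cE^{3/2}$ and
\begin{align}\label{decay}
\|f(t)-\tilde f(t)\|_{L^1}\le E(t)\le\min\big(E(s),\,C(1+t-s)^{-2}\big).
\end{align}

This proves uniqueness for (\ref{B}). Letting $s\to-\infty$, we see that the solution defined for all $t\in\R$ is also unique. It coincides with its translates in time, so it is the unique solution $F$ of (\ref{SB}). Taking $\tilde f=F$ in (\ref{decay}) gives the stated decay.

Finally, suppose that (\ref{T1}) fails. Then there are $\e_j\to0$, realizations in $\mathcal G_{\e_j}$ and times $t_j\le\e_j^{-\theta}$ at which the difference stays away from zero. Along a subsequence, $t_j$ is either bounded or tends to infinity. In the first case, (\ref{unif}) with $n_j=0$ gives a contradiction. In the second case, take $n_j=\lfloor t_j\rfloor$. By (\ref{unif}) and (\ref{decay}), both terms of the difference tend to $\int F\varphi$, which is again a contradiction. So (\ref{T1}) holds, and (\ref{T2}) follows from it and from (\ref{decay}). This completes the proof of Theorem \ref{THM}.

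\end{document}
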